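\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{ques}{Question}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sp}{\mathbb S}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Maximizers of total mean curvature]{Maximizers and sharp bounds for the total mean curvature of fill-ins}
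\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the compact, mean-convex 3-manifolds with nonnegative scalar curvature that maximize the total mean curvature for their boundary metric. They are the convex bodies in $\R^3$ and the flat convex solid tori whose meridian is a systole. It follows that the Mantoulidis--Miao mass of a mean-convex Euclidean domain vanishes only if the domain is convex, which answers their question in the negative. We also prove a conformally invariant upper bound, with sharp constant, for boundaries of any genus, and we compute the supremum of the total mean curvature for every flat torus.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Suppose that a compact Riemannian 3-manifold $(\Omega,g)$ is bounded by a 2-sphere of positive Gauss curvature. The quasi-local mass of Brown and York \cite{BY} compares the mean curvature $H_g$ of this sphere with the mean curvature $H_0$ of its isometric image in $\R^3$:
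\[
\m_{BY}(\p\Omega;\Omega)=\frac1{8\pi}\int_{\p\Omega}(H_0-H_g)\,d\sigma .
\]
Its sign was determined by Shi and Tam.

\begin{thm}[\cite{ST}]\label{thm-ST}
In this setting, if the scalar curvature satisfies $R(g)\ge0$ and $H_g>0$, then
\[
\int_{\p\Omega}H_g\,d\sigma\le\int_{\p\Omega}H_0\,d\sigma .
\]
\end{thm}

Mantoulidis and Miao \cite{MM} viewed this theorem as the solution of a maximization problem that makes sense for every boundary metric. In this paper we find all the maximizers of that problem and give sharp bounds for its value.

\begin{rem}
Manifolds and metrics are smooth up to the boundary. We write $\nu$ for the outward unit normal, $\gamma$ for the induced metric, $A(X,Y)=g(\nabla_X\nu,Y)$, and $H=\tr_\gamma A$. Mean-convex means $H>0$. The area of $(\Sigma,\gamma)$ is $|\Sigma|_\gamma$, and $\sys(\gamma)$ is the length of its shortest noncontractible loop.
\end{rem}

\subsection{Variational results}

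We begin with the notation and results of \cite{MM}.

\begin{df}[Fill-ins]
Given closed, connected, orientable Riemannian surfaces $(\Sigma_j,\gamma_j)$, $1\le j\le k$, let $\FF_{(\Sigma_1,\gamma_1),\dots,(\Sigma_k,\gamma_k)}$ consist of the compact, connected 3-manifolds $(\Omega,g)$ with $R(g)\ge0$ whose boundary is mean-convex and isometric to the disjoint union of these surfaces. The supremum of $\frac1{8\pi}\int_{\p\Omega}H_g\,d\sigma$ over this class is $\Lambda_{(\Sigma_1,\gamma_1),\dots,(\Sigma_k,\gamma_k)}$.
\end{df}

\begin{thm}[\cite{MM}, Theorems 1.2--1.4]\label{thm-MM}\leavevmode
\begin{enumerate}
\item[(a)] $\Lambda$ is additive over boundary components when the classes involved are nonempty.
\item[(b)] $\Lambda_{(\Sigma,\gamma)}<\infty$ if $\Sigma$ is a sphere.
\item[(c)] If a fill-in satisfies $\frac1{8\pi}\int_{\Sigma_j}H_g\,d\sigma=\Lambda_{(\Sigma_j,\gamma_j)}$ for some $j$, then $k=1$ and the fill-in is a flat, mean-convex handlebody.
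\end{enumerate}
\end{thm}

Part (b) has since been extended widely, in connection with a conjecture of Gromov \cite{G}. Higher-dimensional spheres were treated by Shi--Wang--Wei \cite{SWW}. Liu--Shi--Zhu \cite{LSZ} and Chen--Liu--Shi--Zhu \cite{CLSZ} proved finiteness for flat 2-tori and found the optimal bound for product tori. Finiteness for arbitrary boundaries is now known from the work of B\"ar \cite{B1}, Frenck--Hanke--Hirsch \cite{FHH}, and Wang--Wei \cite{WW}. It fails without a lower bound on $H$ \cite{B2,ZW}. The general constants in these works are not sharp. For example, for round spheres and flat tori B\"ar obtains $\int H\le4|\mu_1|\,|\Sigma|_\gamma$, where $\mu_1$ is the Dirac eigenvalue of least modulus; on a Euclidean ball this is twice the actual value.

Part (c) is only a necessary condition. It leaves open the following problem, whose second half is posed in \cite[\S1.2]{MM}.

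\begin{ques}\label{ques}
Which flat mean-convex handlebodies attain $\Lambda$? Is it attained by every mean-convex domain in $\R^3$ bounded by a sphere?
\end{ques}

By a \emph{convex solid torus} we mean a flat manifold $(U\times\R)/\Z$ of the following form. The domain $U\subset\R^2$ is compact and convex, and $\p U$ has positive curvature. The group is generated by $(y,s)\mapsto(Oy,s+b)$, where $b>0$ and $O$ is a rotation preserving $U$. The boundary $\Sigma$ is a flat torus, and the \emph{meridian} $\p U\times\{0\}$ is a closed geodesic. If the meridian has length $\ell$, then
\begin{equation}\label{eq-solid}
\int_\Sigma H\,d\sigma=2\pi b=\frac{2\pi|\Sigma|_\gamma}{\ell}.
\end{equation}
Our main result answers Question \ref{ques} completely.

\begin{thm}[Rigidity]\label{thm-rigidity}
Let $(\Omega,g)\in\FF_{(\Sigma_1,\gamma_1),\dots,(\Sigma_k,\gamma_k)}$ and $1\le j\le k$. Then
\[
\frac1{8\pi}\int_{\Sigma_j}H_g\,d\sigma=\Lambda_{(\Sigma_j,\gamma_j)}
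\]
if and only if $k=1$ and $(\Omega,g)$ is isometric to
\begin{enumerate}
\item[(i)] a convex body in $\R^3$, or
\item[(ii)] a convex solid torus whose meridian has length $\sys(\gamma_1)$.
\end{enumerate}
In particular, $\Lambda_{(\Sigma,\gamma)}$ is not attained if the Gauss curvature of $\gamma$ is negative somewhere. It is never attained in genus at least two, and on a torus it is attained exactly when $\gamma$ is flat.
\end{thm}

That convex bodies attain $\Lambda$ is known from \cite{ST,SWW}, and product solid tori are covered by \cite{LSZ,CLSZ}. The new assertions are that convexity is necessary and that all the solid tori in (ii) are maximizers.

Convexity comes from a second-order condition that holds in every dimension. Call a compact, connected manifold $(\Omega^n,g)$ with nonempty boundary and $R(g)\ge0$ a \emph{local maximizer} if
\[
\int_{\p\Omega}H_{g'}\,d\sigma\le\int_{\p\Omega}H_g\,d\sigma
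\]
for all $g'$ in some $C^\infty$ neighborhood of $g$ that have $R(g')\ge0$ and induce the same boundary metric.

\begin{thm}[Local maximizers]\label{thm-local}
A local maximizer of dimension $n\ge3$ is Ricci-flat and satisfies $H\gamma-A\ge0$ at every boundary point.
\end{thm}

\begin{rem}
Ricci-flatness is the known first-order condition \cite{MST,MM}. The closest precedent for the boundary condition that we know is the work of Z.~Wang \cite{ZW}. He deforms a flat product by a Lie derivative, and uses the Bianchi identity and the Gauss equation to find a gain of third order. There $A=0$, and the deformed mean curvature changes sign. We use the same identities, but our gain is of second order, is produced by $A$, and preserves mean-convexity.
\end{rem}

We turn to upper bounds. Call a triple $(\Omega,g,\Sigma)$ \emph{admissible} if $\Omega$ is a compact, connected 3-manifold, $R(g)\ge0$, $H\ge0$ on $\p\Omega$, and $\Sigma$ is an orientable component of $\p\Omega$ on which $H>0$. An orientation makes $(\Sigma,\gamma)$ a Riemann surface. Normalize the Fubini--Study metric $g_{FS}$ on $\CP^N$ so that projective lines are unit spheres. For a holomorphic map $F:\Sigma\to\CP^N$, define $\rho_F\ge0$ by
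\[
F^*g_{FS}=\rho_F^2\,\gamma,\qquad\text{so that}\qquad\int_\Sigma\rho_F^2\,d\sigma=4\pi\deg F .
\]

\begin{thm}[Sharp finiteness]\label{thm-finite}
Let $(\Omega,g,\Sigma)$ be admissible, with $\Sigma$ of any genus. Every nonconstant holomorphic map $F:\Sigma\to\CP^N$ satisfies
\begin{equation}\label{eq-degree}
\frac1{8\pi}\int_\Sigma H\rho_F\,d\sigma\le\deg F .
\end{equation}
Equality holds if and only if $(\Omega,g)$ is a round Euclidean ball and $F$ is a homothety onto a projective line. Consequently, for every holomorphic immersion $F$,
\begin{equation}\label{eq-Lambda}
\Lambda_{(\Sigma,\gamma)}\le\frac{\deg F}{\min\rho_F}.
\end{equation}
\end{thm}

Every closed Riemann surface admits such an immersion. Thus \eqref{eq-Lambda} bounds $\Lambda$ using only the conformal class and a pointwise upper bound for $\gamma$. On the sphere it gives
\begin{equation}\label{eq-sphere}
\Lambda_{(S^2,\,e^{2w}\gamma_{S^2})}\le\max e^{w}
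\end{equation}
for every smooth $w$, where $\gamma_{S^2}$ is the unit round metric.

\begin{thm}[Tori]\label{thm-torus}
Let $(\Omega,g,\Sigma)$ be admissible, with $\Sigma$ a torus, and let $\gamma_0=\rho^2\gamma$, $\rho>0$, be a flat metric. Then
\begin{equation}\label{eq-torus}
\int_\Sigma H\rho\,d\sigma\le\frac{2\pi|\Sigma|_{\gamma_0}}{\sys(\gamma_0)} .
\end{equation}
If $\Omega$ is orientable and $\p\Omega=\Sigma$, one may replace $\sys(\gamma_0)$ by the length of a closed $\gamma_0$-geodesic generating the kernel of $H_1(\Sigma;\Z)\to H_1(\Omega;\R)$. For every flat metric $\gamma$ on $T^2$,
\begin{equation}\label{eq-value}
\Lambda_{(T^2,\gamma)}=\frac{|T^2|_\gamma}{4\sys(\gamma)} .
\end{equation}
\end{thm}

\begin{rem}
Both upper bounds start from a spinorial inequality of Hijazi and Montiel \cite{HM}. The boundary value problem behind it is also the one used in \cite{B1}. The new ingredients are a trace estimate for a finite-rank compression of $\db^{-1}$ and, on the torus, a test spinor adapted to $H$. Bounding spectral quantities by the degree of a holomorphic map is an idea familiar from Yang--Yau \cite{YY}. Systolic estimates for tori under a negative scalar curvature bound appear in \cite{BH,YW}. We do not compute $\Lambda$ for any metric whose curvature is negative somewhere.
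\end{rem}

\subsection{Quasi-local mass}

For $(\Omega,g)\in\FF_{(\Sigma,\gamma)}$ with $\Sigma$ a sphere, the mass of Mantoulidis and Miao is
\begin{equation}\label{eq-mass}
\m(\Sigma;\Omega)=\Lambda_{(\Sigma,\gamma)}-\frac1{8\pi}\int_\Sigma H_g\,d\sigma\ \ge0 .
\end{equation}
Their definition also allows competitors with additional minimal boundary components, which does not change the supremum \cite[Proposition 5.1]{MM}.

\begin{thm}[Vanishing of $\m$]\label{thm-mass}
We have $\m(\Sigma;\Omega)=0$ if and only if $(\Omega,g)$ is isometric to a convex body in $\R^3$. There are star-shaped, mean-convex domains in $\R^3$ with $\m(\Sigma;\Omega)>0$.
\end{thm}

\begin{rem}
Eichmair, Miao, and Wang \cite{EMW} extended Theorem \ref{thm-ST} to star-shaped, mean-convex hypersurfaces of positive scalar curvature. Theorem \ref{thm-mass} shows that the scalar curvature hypothesis on the hypersurface cannot be dropped.
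\end{rem}

\subsection*{Organization of the paper}
Section \ref{sec-lemmas} contains three lemmas. Theorems \ref{thm-finite} and \ref{thm-torus} are proved in Section \ref{sec-bounds}, Theorems \ref{thm-local} and \ref{thm-rigidity} in Section \ref{sec-max}, and Theorem \ref{thm-mass} in Section \ref{sec-mass}.

\section{Technical lemmas}\label{sec-lemmas}

Let $(\Omega,g,\Sigma)$ be admissible, with $\Omega$ oriented and hence spin. Fix a spin structure and a flat Hermitian line bundle $L$ on $\Omega$. Let $\Sp$ be the spinor bundle twisted by $L$, and let $D$ be its Dirac operator.

Along $\p\Omega$, the eigenspaces of Clifford multiplication by $i\nu$ give a splitting $\Sp=\Sp_+\oplus\Sp_-$. The boundary Dirac operator $D_\p$ is formally self-adjoint and interchanges the summands. We label them so that $\Sp_+|_\Sigma=S\otimes L$, where $S$ is a holomorphic square root of the canonical bundle. On $\Sp_+|_\Sigma$ the operator $D_\p$ is $\db$, followed by a bundle isomorphism.

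Let $z=x+iy$ be a conformal coordinate with $\gamma=e^{2u}|dz|^2$, and use a parallel unit frame of $L$. For $\phi=\varphi\,dz^{1/2}$ we have
\begin{equation}\label{eq-local}
|\phi|^2=e^{-u}|\varphi|^2,\qquad|D_\p\phi|^2=4e^{-3u}|\varphi_{\bar z}|^2 .
\end{equation}
Put $V=\frac14He^u$. For $\phi=\varphi\,dz^{1/2}$ and $\psi=\beta\,dz^{1/2}d\bar z$, define the coordinate-independent norms
\[
\|\phi\|_0^2=\int_\Sigma V|\varphi|^2\,dx\,dy,\qquad
\|\psi\|_1^2=\int_\Sigma V^{-1}|\beta|^2\,dx\,dy .
\]
The next lemma is the inequality of \cite{HM}. We include the proof because we need the twist by $L$ and the additional boundary components.

\begin{lemma}[Boundary inequality]\label{lem-HM}
Every smooth section $\phi$ of $S\otimes L$ over $\Sigma$ satisfies
\[
\|\phi\|_0\le\|\db\phi\|_1 .
\]
If equality holds, there is a parallel section $\Phi$ of $\Sp$ with $\Phi_+=\phi$ and $\Phi_-=\frac2HD_\p\phi$ on $\Sigma$, and with $\Phi_+=0$ on $\p\Omega\setminus\Sigma$.
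\end{lemma}

\begin{proof}
Since $L$ is flat, the Lichnerowicz formula shows that every solution of $D\Phi=0$ satisfies
\begin{equation}\label{eq-Reilly}
\int_\Omega\Big(|\nabla\Phi|^2+\frac{R(g)}4|\Phi|^2\Big)
=\int_{\p\Omega}\Big(2\re\la D_\p\Phi_+,\Phi_-\ra-\frac H2|\Phi|^2\Big).
\end{equation}
Green's formula also gives $\int_{\p\Omega}|\Phi_+|^2=\int_{\p\Omega}|\Phi_-|^2$. So if either $\Phi_+$ or $\Phi_-$ vanishes on $\p\Omega$, both do. Then $\Phi$ is parallel by \eqref{eq-Reilly}, and hence zero.

The boundary conditions $\Phi_+=0$ and $\Phi_-=0$ are elliptic for $D$ and adjoint to each other; see \cite{HM} or \cite[\S2]{B1}. By the Fredholm alternative there is a smooth solution of $D\Phi=0$ with $\Phi_+=\phi$ on $\Sigma$ and $\Phi_+=0$ on the other components. Those components contribute nonpositively to the right side of \eqref{eq-Reilly}. Completing the square on $\Sigma$, we find
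\[
\int_\Omega|\nabla\Phi|^2+\int_\Sigma\frac H2\Big|\Phi_--\frac2HD_\p\phi\Big|^2
\le\int_\Sigma\Big(\frac2H|D_\p\phi|^2-\frac H2|\phi|^2\Big).
\]
By \eqref{eq-local}, the right side is $2(\|\db\phi\|_1^2-\|\phi\|_0^2)$. Both claims follow.
\end{proof}

In the next lemma, $G=\Ric-\frac12Rg$ is the Einstein tensor and $c_n=\frac{4(n-1)}{n-2}$. Linearizations at $g$ are denoted by $G'$ and $R'$, and $h^T$ is the restriction of a 2-tensor $h$ to $T\p\Omega$. Recall that if $u>0$ and $u=1$ on $\p\Omega$, then $\tilde g=u^{4/(n-2)}g$ has
\begin{equation}\label{eq-conf}
R(\tilde g)=u^{-\frac{n+2}{n-2}}\big(-c_n\Delta u+R(g)u\big),\qquad
H_{\tilde g}=H_g+\frac{c_n}2\p_\nu u .
\end{equation}

\begin{lemma}[Variations]\label{lem-var}
Let $(\Omega^n,g)$, $n\ge3$, be compact, connected, and scalar-flat, with nonempty boundary. Let $h$ be a symmetric 2-tensor with $h^T=0$. There is a smooth family of scalar-flat metrics $\tilde g_t$, with $\tilde g_0=g$ and fixed boundary metric, such that $I(t)=2\int_{\p\Omega}H_{\tilde g_t}\,d\sigma$ satisfies
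\[
I'(0)=-\int_\Omega\la G,h\ra .
\]
If $g$ is Ricci-flat, then also
\begin{equation}\label{eq-second}
I''(0)=-\int_\Omega\la G'(h),h\ra-2c_n\int_\Omega|\nabla v|^2,
\end{equation}
where $c_n\Delta v=R'(h)$ and $v=0$ on $\p\Omega$.
\end{lemma}

\begin{proof}
Let $g_t=g+th$. For small $|t|$, the problem
\[
-c_n\Delta_{g_t}u_t+R(g_t)u_t=0,\qquad u_t|_{\p\Omega}=1,
\]
has a unique solution. It is positive and smooth in $t$, with $u_0=1$ and $\p_tu_t|_{t=0}=v$. Set $\tilde g_t=u_t^{4/(n-2)}g_t$. By \eqref{eq-conf} and the divergence theorem,
\[
I(t)=\Big[\int_\Omega R(g_t)\,dv_{g_t}+2\int_{\p\Omega}H_{g_t}\,d\sigma\Big]+\int_\Omega R(g_t)(u_t-1)\,dv_{g_t}.
\]
The bracket is the Einstein--Hilbert action with its boundary term. Because $h^T=0$, its derivative at every $t$ is $-\int_\Omega\la G(g_t),h\ra_{g_t}\,dv_{g_t}$. The last integral is
\[
t^2\int_\Omega R'(h)v+O(t^3)=-c_nt^2\int_\Omega|\nabla v|^2+O(t^3).
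\]
This gives both formulas.
\end{proof}

\begin{lemma}[Developing]\label{lem-flat}
Let $(\Omega,g)$ be a compact, connected, flat 3-manifold whose boundary is nonempty and orientable, with $A\ge0$ and $H>0$. Then it is a convex body in $\R^3$ or a convex solid torus.
\end{lemma}

\begin{proof}
The universal cover is complete and locally isometric to convex subsets of $\R^3$. The developing map therefore sends each shortest path to a straight segment of the same length. Hence it is an isometry onto a closed convex set $C\subset\R^3$. The deck group $\Gamma$ acts on $C$ freely, discretely, and cocompactly by Euclidean motions.

Write $C=C_0\times\R^m$, where $C_0$ contains no line. This splitting is preserved by $\Gamma$. If $C_0$ were unbounded, it would contain arbitrarily long segments. Using $\Gamma$ to move their midpoints into a fixed compact set, we would obtain a line in $C_0$ as a limit. So $C_0$ is compact, and $\Gamma$ fixes its centroid $o$. Thus $\Gamma$ acts freely and cocompactly on $\{o\}\times\R^m$.

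Since $H>0$, we have $m\le1$. If $m=0$, then $\Gamma$ is trivial. If $m=1$, then $\Gamma$ is generated by a map $(y,s)\mapsto(Oy,s+b)$ with $b>0$, where $O$ is an isometry of $C_0$ fixing $o$. Orientability of the boundary makes $O$ a rotation.
\end{proof}

\section{Upper bounds for $\Lambda$}\label{sec-bounds}

We may assume in this section that $\Omega$ is oriented. Otherwise we pass to the orientation double cover. There $\Sigma$ lifts to two isometric copies, and either copy gives an admissible triple.

\begin{proof}[Proof of Theorem \ref{thm-finite}]
Take $L$ trivial and put $d=\deg F$. By Lemma \ref{lem-HM}, $H^0(\Sigma,S)=0$. Riemann--Roch then gives $H^1(\Sigma,S)=0$, so $\db$ is invertible on smooth sections of $S$. Its inverse has norm at most $1$ from $\|\cdot\|_1$ to $\|\cdot\|_0$.

The integral kernel of $\db^{-1}$, with respect to coordinate area, is $\frac1\pi s(z,w)$, where $s$ is the Szeg\H o kernel \cite[Chapter II]{F}. This is the section of $S\boxtimes S$ that is holomorphic off the diagonal and, near the diagonal, has the form
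\[
s(z,w)=\frac1{z-w}+\text{holomorphic}.
\]

Let $E=F^*\mathcal O(-1)$, a holomorphic line subbundle of $\Sigma\times\C^{N+1}$ of degree $-d$. Let $P(z)$ be the orthogonal projection onto $E_z$, and let $Q=1-P$. Letting $\db^{-1}$ act componentwise on $\C^{N+1}$-valued sections, we define
\[
\KK=Q\,\db^{-1}P .
\]
Then $\|\KK\psi\|_0\le\|\psi\|_1$. We will compute the rank of $\KK$ from above and its kernel on the diagonal.

First, $\KK$ has rank at most $d$. Let $W=\C^{N+1}/E$. If $\phi=\db^{-1}P\psi$, then $\db\phi$ takes values in $E$, so the image of $\phi$ in $S\otimes W$ is holomorphic. That image determines $Q\phi$. The space $H^1(S\otimes W)$ is a quotient of $H^1(S)^{N+1}=0$. Hence Riemann--Roch gives
\[
\dim H^0(S\otimes W)=\deg W=d .
\]

Next, the kernel of $\KK$ is $\KK(z,w)=\frac1\pi s(z,w)Q(z)P(w)$. Let $f$ be a local holomorphic frame of $E$. Then
\[
Q(z)P(w)=Q(z)\big(f(w)-f(z)\big)\frac{f(w)^*}{|f(w)|^2}.
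\]
The factor $f(w)-f(z)$ cancels the pole of $s$. So the kernel is smooth, and
\[
\KK(z,z)=-\frac{Qf'\,f^*}{\pi|f|^2}.
\]
In our normalization, $F^*g_{FS}=4|Qf'|^2|f|^{-2}|dz|^2$. The operator norm of the matrix $\KK(z,z)$ is therefore
\begin{equation}\label{eq-diag}
|\KK(z,z)|=\frac{\rho_Fe^u}{2\pi}.
\end{equation}

Now take a singular value decomposition of $\KK$. There are $r\le d$ numbers $\lambda_j\in(0,1]$ and smooth sections $a_j$, $b_j$, orthonormal for $\|\cdot\|_0$ and $\|\cdot\|_1$ respectively, such that in local frames
\[
\KK(z,w)=\sum_{j=1}^r\lambda_j\frac{a_j(z)\,b_j(w)^*}{V(w)} .
\]
Setting $w=z$ and using \eqref{eq-diag} and the Cauchy--Schwarz inequality, we obtain
\begin{align*}
\frac1{8\pi}\int_\Sigma H\rho_F\,d\sigma
&=\int_\Sigma V|\KK(z,z)|\,dx\,dy\\
&\le\sum_{j=1}^r\lambda_j\int_\Sigma|a_j||b_j|\,dx\,dy
\le\sum_{j=1}^r\lambda_j\le d .
\end{align*}
This proves \eqref{eq-degree}, and \eqref{eq-Lambda} follows.

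Suppose that equality holds. Then $\lambda_1=1$, and $\phi=\db^{-1}Pb_1$ satisfies
\[
1=\|Q\phi\|_0\le\|\phi\|_0\le\|Pb_1\|_1\le1 .
\]
Thus every component of $\phi$ gives equality in Lemma \ref{lem-HM}. We obtain a nonzero parallel section $\Phi$ of $\Sp\otimes\C^{N+1}$. On $\Sigma$, its part $\Phi_-=\frac2HD_\p\phi$ takes values in $E$ and is not identically zero. On $\p\Omega\setminus\Sigma$ we have $\Phi_+=0$.

View $\Phi$ as a parallel map $\Sp^*\to\C^{N+1}$. If it had rank one, its image would be a fixed line, and $F$ would be constant on the open set where $\Phi_-\ne0$. So $\Phi$ is injective. It follows that $\Sp$ and $T\Omega$ have parallel trivializations, so $g$ is flat. It also follows that $\Phi_+$ vanishes nowhere, so $\p\Omega=\Sigma$. In particular, equality cannot occur in the double cover of a nonorientable $\Omega$.

We also have $F(x)=\Phi(\Sp_-^*|_x)$. In a parallel trivialization, $x\mapsto\Sp_-^*|_x\in\CP^1$ is the Gauss map followed by a conformal identification of $S^2$ with $\CP^1$. Since $F$ is holomorphic, the Gauss map is weakly conformal. The principal curvatures thus have equal absolute values, and $H>0$ makes them equal and positive. By Lemma \ref{lem-flat}, $\Omega$ is a convex body with umbilic boundary, that is, a round ball.

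Finally, on a ball of radius $r_0$, the Cauchy--Schwarz inequality gives
\[
\int_\Sigma H\rho_F\,d\sigma\le\frac2{r_0}(4\pi r_0^2)^{1/2}(4\pi d)^{1/2}=8\pi\sqrt d .
\]
So on a ball, equality in \eqref{eq-degree} holds exactly when $d=1$ and $\rho_F$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-torus}]
By Poincar\'e--Lefschetz duality, the kernel of $H_1(\Sigma;\Q)\to H_1(\Omega;\Q)$ is isotropic for the intersection form. Its dimension is therefore at most one, and it is exactly one if $\p\Omega=\Sigma$. So there is a closed real 1-form $\alpha$ on $\Omega$, with rational periods, whose restriction to $\Sigma$ is not exact. Let $\mu\in H_1(\Sigma;\Z)$ be a primitive class with $\int_\mu\alpha=0$. If $\p\Omega=\Sigma$, then $\mu$ generates the kernel named in the theorem.

Let $\ell\ge\sys(\gamma_0)$ be the length of a closed $\gamma_0$-geodesic in the class $\mu$. Write
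\[
(\Sigma,\gamma_0)=\big(\C/(\ell\Z+\tau\Z),\,|dz|^2\big),
\]
with $\mu$ corresponding to the period $\ell$. Then $\gamma=e^{2u}|dz|^2$ with $e^{-u}=\rho$, and $V=\frac14He^u$ is a positive periodic function. Let $\overline V$ be its average with respect to $dx\,dy$.

Take $L$ to be the trivial line bundle with connection $d+it\alpha$, where $t\in\R$. Its holonomy is trivial along $\mu$, and its holonomy along $\tau$ takes every value as $t$ varies. Sections of $S\otimes L$ are therefore functions on $\C$ satisfying
\[
\varphi(z+\ell)=e^{i\xi\ell}\varphi(z),\qquad\varphi(z+\tau)=e^{i\theta}\varphi(z).
\]
Here $\xi\in\{0,\pi/\ell\}$ is fixed by the spin structure, while $\theta$ is at our disposal. Choose $\theta=\xi\re\tau$.

Since $V/\overline V-1$ has average zero, there is a smooth periodic complex function $w$ with
\[
w_{\bar z}=\frac{i\xi}2\Big(\frac V{\overline V}-1\Big).
\]
The nowhere vanishing function $\varphi=e^{i\xi x+w}$ is a section of $S\otimes L$, and
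\[
|\varphi_{\bar z}|=\frac{\xi}{2\overline V}\,V|\varphi| .
\]
Lemma \ref{lem-HM} now gives
\[
\int_\Sigma V|\varphi|^2\,dx\,dy\le\frac{\xi^2}{4\overline V^2}\int_\Sigma V|\varphi|^2\,dx\,dy .
\]
Hence $\overline V\le\xi/2\le\pi/(2\ell)$, and
\[
\int_\Sigma H\rho\,d\sigma=4\overline V\,|\Sigma|_{\gamma_0}\le\frac{2\pi|\Sigma|_{\gamma_0}}\ell .
\]
This proves \eqref{eq-torus} and its refinement. Taking $\rho=1$ gives the upper bound in \eqref{eq-value}.

For the lower bound, write the given flat torus as $\C/(\ell\Z+(a+ib)\Z)$ with $\ell=\sys(\gamma)$ and $b>0$. Let $U$ be a round disk of circumference $\ell$, and let $O$ be the rotation through the angle $2\pi a/\ell$. The resulting convex solid torus is a fill-in. By \eqref{eq-solid}, its total mean curvature is $2\pi|T^2|_\gamma/\ell$.
\end{proof}

\section{Maximizers}\label{sec-max}

\begin{proof}[Proof of Theorem \ref{thm-local}]
We first recall why $g$ is Ricci-flat. Let $u>0$ solve $-c_n\Delta u+R(g)u=0$ with $u=1$ on $\p\Omega$. By \eqref{eq-conf}, the metrics $(1+t(u-1))^{4/(n-2)}g$, $0\le t\le1$, have nonnegative scalar curvature. Their total mean curvature exceeds that of $g$ by $\frac t2\int_\Omega R(g)u$. Hence $R(g)=0$. Lemma \ref{lem-var} then gives $\int_\Omega\la G,h\ra=0$ whenever $h^T=0$, so $g$ is Ricci-flat.

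Let $\Pi=H\gamma-A$, and suppose that $\Pi$ has a negative eigenvalue at some boundary point. Choose a coordinate $x^1$ on $\p\Omega$ near that point, and a cutoff function $\chi\not\equiv0$, such that $\Pi(\nabla x^1,\nabla x^1)<0$ on the support of $\chi$. For large $\lambda$, put
\[
f=\chi\cos(\lambda x^1).
\]
All constants below are independent of $\lambda$.

Let $s$ be the distance to $\p\Omega$, and pull back $f$ and $A$ to a collar by the nearest-point projection. Fix a smooth function $\eta$ that equals $1$ near $0$ and vanishes on $[1,\infty)$. Let $X$ be any smooth vector field on $\Omega$ with $X=f\nu$ on $\p\Omega$. Define
\[
q=-2\eta(\lambda s)fA,\qquad h=\mathcal L_Xg+q .
\]
Since $(\mathcal L_Xg)^T=2fA$, we have $h^T=0$. We claim that, for this $h$,
\begin{equation}\label{eq-claim}
I''(0)=-2\int_{\p\Omega}\Pi(\nabla f,\nabla f)\,d\sigma+O(\lambda).
\end{equation}

Because $g$ is Ricci-flat, $G'(\mathcal L_Xg)=\mathcal L_XG=0$, and likewise $R'(\mathcal L_Xg)=0$. These identities are pointwise, so they do not require $X$ to be tangent to the boundary. Thus \eqref{eq-second} becomes
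\begin{equation}\label{eq-three}
I''(0)=-\int_\Omega\la G'(q),\mathcal L_Xg\ra-\int_\Omega\la G'(q),q\ra-2c_n\int_\Omega|\nabla v|^2,
\end{equation}
where $c_n\Delta v=R'(q)=\dv(\dv q-d\tr q)$ and $v=0$ on $\p\Omega$.

We have $|\nabla^jq|\le C\lambda^j$ for $j\le2$, and the support of $q$ has volume $O(\lambda^{-1})$. So the second term in \eqref{eq-three} is $O(\lambda)$. Multiplying the equation for $v$ by $v$ and integrating by parts gives
\[
\int_\Omega|\nabla v|^2\le C\int_\Omega|\nabla q|^2=O(\lambda),
\]
so the third term is $O(\lambda)$ as well.

For the first term, the linearized Bianchi identity gives $\dv G'(q)=0$. Therefore
\begin{equation}\label{eq-Bianchi}
\int_\Omega\la G'(q),\mathcal L_Xg\ra=2\int_{\p\Omega}f\,G'(q)(\nu,\nu)\,d\sigma .
\end{equation}
We linearize the Gauss equation
\[
2G(\nu,\nu)=H^2-|A|^2-R(\gamma)
\]
in the direction $q$. The variation of $\nu$ does not contribute on the left, since $G=0$. The variation of $H^2-|A|^2$ involves only $q$ and $\nabla q$, so it is $O(\lambda)$. Since $q^T=-2fA$, the variation of $R(\gamma)$ is
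\begin{align*}
\dv_\gamma\dv_\gamma q^T&-\Delta_\gamma\tr_\gamma q^T-\la\Ric_\gamma,q^T\ra\\
&=-2\la A,\nabla_\gamma^2f\ra+2H\Delta_\gamma f+O(\lambda)
=2\la\Pi,\nabla^2_\gamma f\ra+O(\lambda).
\end{align*}
Substituting into \eqref{eq-Bianchi} and integrating by parts on $\p\Omega$, we get
\begin{align*}
\int_\Omega\la G'(q),\mathcal L_Xg\ra
&=-2\int_{\p\Omega}f\la\Pi,\nabla_\gamma^2f\ra\,d\sigma+O(\lambda)\\
&=2\int_{\p\Omega}\Pi(\nabla f,\nabla f)\,d\sigma+O(\lambda).
\end{align*}
This proves \eqref{eq-claim}.

By the Riemann--Lebesgue lemma,
\[
I''(0)=-\lambda^2\int_{\p\Omega}\chi^2\,\Pi(\nabla x^1,\nabla x^1)\,d\sigma+o(\lambda^2).
\]
Fix $\lambda$ so large that this is positive. Since $I'(0)=0$, we have $I(t)>I(0)$ for all small $t\ne0$. The metrics $\tilde g_t$ are scalar-flat, induce $\gamma$, and converge smoothly to $g$ as $t\to0$. This contradicts local maximality.
\end{proof}

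\begin{proof}[Proof of Theorem \ref{thm-rigidity}]
Suppose that equality holds for some $j$. By Theorem \ref{thm-MM}(c), $k=1$. Mean-convexity is an open condition, so $g$ is a local maximizer. By Theorem \ref{thm-local}, $g$ is flat and $H\gamma-A\ge0$. On a surface, $H\gamma-A$ and $A$ have the same eigenvalues, so $A\ge0$. Lemma \ref{lem-flat} shows that $\Omega$ is a convex body or a convex solid torus.

By \eqref{eq-solid} and \eqref{eq-value}, a convex solid torus attains $\Lambda$ if and only if its meridian has length $\sys(\gamma_1)$.

It remains to check that every mean-convex convex body $C$ attains $\Lambda$. This is contained in \cite[\S5]{SWW}, and for smooth bodies it has the following short proof. Let $\gamma$ and $H_0$ be the metric and mean curvature of $\Sigma=\p C$. Place the origin inside $C$, and let $p$ be the gauge function of $C$. The surfaces
\[
\{x:p(x)+|x|/i=1\}
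\]
have positive Gauss curvature and converge smoothly to $\Sigma$ as $i\to\infty$. Regard their metrics $\gamma^{(i)}$ as metrics on $\Sigma$ by radial projection.

Let $(\Omega,g)\in\FF_{(\Sigma,\gamma)}$ be arbitrary, and solve $-8\Delta w+R(g)w=1$ with $w=0$ on $\p\Omega$. For small $\varepsilon>0$, the metric $g_\varepsilon=(1+\varepsilon w)^4g$ induces $\gamma$ and has $R>0$ and $H>0$. Extend the tensors $\gamma^{(i)}-\gamma$ to $\Omega$ so that they tend to zero smoothly, and add them to $g_\varepsilon$. For large $i$ this gives a fill-in of $(\Sigma,\gamma^{(i)})$. Apply Theorem \ref{thm-ST} to it, and let $i\to\infty$ and then $\varepsilon\to0$. We obtain
\[
\int_\Sigma H_g\,d\sigma\le\int_\Sigma H_0\,d\sigma,
\]
so $C$ attains $\Lambda_{(\Sigma,\gamma)}$.

The final assertions hold because the boundaries in (i) and (ii) have nonnegative Gauss curvature, and because every flat torus bounds a solid torus as in (ii), by the proof of Theorem \ref{thm-torus}.
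\end{proof}

\begin{rem}
The proof also classifies the fill-ins that are local maximizers: they are exactly the convex bodies and the convex solid tori, with no condition on the meridian. Indeed, by \eqref{eq-solid} and the refinement in Theorem \ref{thm-torus}, a convex solid torus maximizes among all mean-convex metrics on the same manifold with $R\ge0$ and the same boundary metric.
\end{rem}

\section{Application to $\m(\Sigma;\Omega)$}\label{sec-mass}

\begin{proof}[Proof of Theorem \ref{thm-mass}]
By \eqref{eq-mass}, the mass vanishes exactly when $(\Omega,g)$ attains $\Lambda_{(\Sigma,\gamma)}$. Since $\Sigma$ is a sphere, Theorem \ref{thm-rigidity} shows that this happens exactly when $\Omega$ is a convex body.

For an example with positive mass, take a smooth convex surface of revolution with $H>0$ that contains a cylindrical band. Push its profile curve inward by a $C^2$-small bump supported inside the band. The new surface is still star-shaped and mean-convex, but its Gauss curvature is negative somewhere. The domain it bounds is therefore not isometric to a convex body, and it has $\m(\Sigma;\Omega)>0$.
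\end{proof}

\end{document}
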